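\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{\bf Decay of Multilinear Oscillatory Integrals with Nondegenerate Polynomial Phases}
\author{Claude}
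\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a multilinear oscillatory integral with polynomial phase $P$, formed with linear maps $\pi_j$ having algebraic coefficients, tends to zero uniformly over bounded functions if and only if $P$ is not a sum of polynomials $p_j\circ\pi_j$. There is no restriction on the number, the ranks or the relative position of the maps. For such maps this answers the qualitative form of a question of Christ, Li, Tao and Thiele. Smooth phases and exponential sums over prime fields are also treated.
\end{abstract}

\section{Introduction}

The object of this paper is the multilinear form
\begin{equation}\label{form}
\Lambda(S;f_1,\dots,f_N)=\int_{\R^m}e^{iS(x)}\prod_{j=1}^Nf_j(\pi_jx)\,\varphi(x)\,dx,
\end{equation}
where $N\ge1$, the maps $\pi_j:\R^m\to\R^{\kappa_j}$ are linear and surjective, $\varphi\in L^1(\R^m)$ and $S$ is real-valued. Denote by $\|\Lambda(S)\|$ the supremum of its absolute value over all Borel functions with $|f_j|\le1$. We ask for which real polynomials $P$
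\begin{equation}\label{decay}
\lim_{|\lambda|\to\infty}\|\Lambda(\lambda P)\|=0 .
\end{equation}

When $N=2$ and $\pi_1,\pi_2$ are complementary projections, (\ref{form}) is the bilinear form of an oscillatory integral operator. Ricci and Stein \cite{RS} showed that it has power decay unless $P(x,y)=p(x)+q(y)$. For two real variables the theory is essentially complete. Phong and Stein \cite{PS} found the sharp $L^2$ decay. The endpoint $L^p$ estimates were proved by Shi and Yan \cite{SY} for homogeneous polynomials and by Xiao \cite{Xiao} for analytic phases. Products of functions of separate coordinates were treated in \cite{PSS}.

If $\sum\kappa_j>m$, even the existence of decay becomes a difficult problem. Call $P$ \emph{degenerate} if $P=\sum_jp_j\circ\pi_j$ with polynomials $p_j$, and \emph{nondegenerate} otherwise. A degenerate phase can be absorbed into the $f_j$. Christ, Li, Tao and Thiele \cite{CLTT} asked whether this is the only obstruction. They posed the question both for power decay and in the form (\ref{decay}).

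Our main result answers the second question for all maps with algebraic coefficients. Fix a norm on the polynomials of degree at most $D$, and let $|P|_{\rm nd}$ be the distance from $P$ to the degenerate ones.

\begin{theorem}\label{main}
Assume that the matrices of $\pi_1,\dots,\pi_N$ have algebraic entries. Then {\rm(\ref{decay})} holds for every $\varphi$ if and only if $P$ is nondegenerate. Moreover, for each $\varphi$ and $D$ there is a function $\Theta$, with $\Theta(t)\to0$ as $t\to\infty$, such that
$$\|\Lambda(P)\|\le\Theta(|P|_{\rm nd})$$
for all real polynomials $P$ of degree at most $D$.
\end{theorem}

For example, the phase $x\cdot y$ on $\R^n\times\R^n$ decays against any number of functions $f_j(A_jx,B_jy)$, where $A_j,B_j$ are rational matrices of full row rank with $A_jB_j^T=0$. Indeed, $\sum_i\partial_{x_i}\partial_{y_i}$ annihilates all these functions but not the phase.

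The argument also applies to general real maps and to smooth phases. Following Christ \cite{C1}, we say that $P$ has a \emph{finite witness} if there is a finite set on which $P$ does not agree with any function of the form $\sum_jg_j\circ\pi_j$.

\begin{theorem}\label{second}
We have $\|\Lambda(\lambda S)\|\to0$ as $|\lambda|\to\infty$ in each of the following cases.

{\rm(i)} The $\pi_j$ are arbitrary, and $S$ is a polynomial with a finite witness.

{\rm(ii)} The $\pi_j$ have algebraic entries, $S\in C^\infty(\R^m)$, and at almost every point where $\varphi\neq0$ some Taylor polynomial of $S$ is nondegenerate.
\end{theorem}

Let us compare these statements with earlier work. In \cite{CLTT}, power decay was proved when all $\kappa_j=m-1$, and when all $\kappa_j=1$, $N<2m$ and the maps are in general position. It was also proved there for phases which are not annihilated by some operator $\prod_j(w_j\cdot\nabla)$ with $w_j\in\ker\pi_j$; Greenblatt \cite{Gr} extended this to smooth phases. For a polynomial this condition forces $\deg P\ge N$. Further special configurations were settled in \cite{C2}, \cite{CO} and \cite{DMV}.

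The closest work is that of Christ \cite{C1}. For rational maps he proved that nondegenerate polynomials have finite witnesses. He then used the multidimensional Szemer\'edi theorem to obtain the sublevel set estimate which (\ref{decay}) would imply, and left (\ref{decay}) itself open. Our results have two limitations. The proof gives no explicit rate $\Theta$, so it does not decide the question of power decay. For maps with transcendental entries, it says nothing about phases without a finite witness.

We deduce both theorems from a statement in ergodic theory. Throughout, $G$ is a finite-dimensional vector space over $\Q$, regarded as a discrete group, and $\Sym^dG$ is its symmetric power over $\Q$. A \emph{system} is a standard probability space $(X,\mu)$ with a measure preserving action $(T^g)_{g\in G}$. For a subspace $K\subset G$, let $\cI(K)$ be the $\sigma$-algebra of $K$-invariant sets. Write $T^gF=F\circ T^g$ and $\Delta_gF=T^gF\cdot\overline F$.

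\begin{defn}
A function $\Phi$ on $X$ with $|\Phi|=1$ is a \emph{phase polynomial of degree at most $d$} if all the functions $\Delta_{g_1}\cdots\Delta_{g_d}\Phi$ are $G$-invariant. For $d\ge1$ these functions depend symmetrically and multiplicatively on the $g_i$. They define a homomorphism $\sigma_\Phi$ from $\Sym^dG$ to the invariant unimodular functions, called the \emph{symbol} of $\Phi$.
\end{defn}

\begin{theorem}\label{ergodic}
Let $K_1,\dots,K_N$ be subspaces of $G$, let $d\ge1$, and let $z\in\Sym^dG$ have zero image in every $\Sym^d(G/K_j)$. If $\Phi$ is a phase polynomial of degree at most $d$, then
$$\E\big(\Phi\,\big|\,\cI(K_1)\vee\dots\vee\cI(K_N)\big)=0\quad\text{a.e. on }\{\sigma_\Phi(z)\ne1\}.$$
\end{theorem}

The main difficulty is that several $f_j$ may contain arbitrary functions of the variables they share. In general no Gowers norm controls the form, and there is no reduction to polynomial phases or nilsequences. We instead place $\Phi$ in a finite tower of factors, each layer of which is generated by \emph{products} of invariant functions, and remove the layers from the top. Such a product is cancelled exactly by a suitable signed sum of linear substitutions. This operation increases the number of maps, but it can be chosen to preserve nondegeneracy and to shorten the tower.

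We use the structure theory of Furstenberg \cite{F} and Zimmer \cite{Zi}, applied to several subgroups at once as in \cite{FK}. We also use a commutator argument of Host and Kra \cite{HK}, and Austin's idea \cite{A} of simplifying a system by extending it.

Section 2 contains elementary lemmas and the construction of the substitutions. The layers of the tower are produced in \S3. In \S4 we study the intersection of layers attached to different subspaces. Theorem \ref{ergodic} is proved in \S5 and Theorem \ref{main} in \S6. In \S7 we prove Theorem \ref{second} and give applications to equidistribution and to exponential sums.

\section{Some Basic Lemmas}

A \emph{factor} is a $G$-invariant sub-$\sigma$-algebra, taken modulo null sets. We identify it with the corresponding quotient system. Any family of functions generating a factor has a countable subfamily which does so.

Functions and factors are identified with their lifts to extensions. By taking relatively independent joinings, finitely many extensions of factors of $X$ can be realized inside one extension of $X$. For a factor $\cY$, let $X^\N_\cY$ be the relatively independent joining over $\cY$ of countably many copies of $X$. Its points are $(x_0,x_1,\dots)$, and it extends $X$ through the coordinate $x_0$.

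Let $H$ be a subspace of $G$. An \emph{$H$-eigenfunction over $\cY$} is a unimodular function $F$ such that $\Delta_hF$ is $\cY$-measurable for all $h\in H$. These functions form a $G$-invariant group under multiplication.

\begin{lemma}\label{zeroone}
Suppose that $\cI(H)\subset\cY$ and that $F$ is an $H$-eigenfunction over $\cY$. Then $\E(F|\cY)=1_EF$ for some $E\in\cI(H)$.
\end{lemma}

\begin{proof}
The function $u=\overline F\,\E(F|\cY)$ is $H$-invariant, hence $\cY$-measurable. Therefore $uF=\E(uF|\cY)=u^2F$, and $u$ is an indicator function.
\end{proof}

\begin{lemma}\label{meanzero}
In an ergodic system, a phase polynomial of degree at most $d$, $d\ge1$, with nontrivial symbol has integral zero.
\end{lemma}

\begin{proof}
The values of $\sigma_\Phi$ are constants. If $d=1$, use $\int\Phi=\sigma_\Phi(g)\int\Phi$. Let $d\ge2$. The elements $g$ for which $\Delta_g\Phi$ has trivial symbol in degree $d-1$ form a proper subgroup $G_0$. It has infinite index, since $G$ is divisible. By induction, translates of $\Phi$ by elements of distinct cosets of $G_0$ are orthonormal. They all have the same integral, which vanishes by Bessel's inequality.
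\end{proof}

\begin{lemma}\label{replace}
Let $\cA$ and $\cD\subset\cC$ be factors, and let $\cA'$ be generated by the functions $\E(f|\cC)$ with $f\in L^\infty(\cA)$. A bounded function which is measurable for both $\cA\vee\cD$ and $\cC$ is measurable for $\cA'\vee\cD$.
\end{lemma}

\begin{proof}
Approximate it in $L^2$ by sums of products $fg$ with $f\in L^\infty(\cA)$ and $g\in L^\infty(\cD)$, and apply $\E(\cdot|\cC)$.
\end{proof}

Fix $d\ge1$. A \emph{datum} is a triple $(G,\cK,z)$ with the following properties: $\cK$ is a finite set of subspaces of $G$ which contains $G$ and is closed under sums, and $z\in\Sym^dG$ has zero image in $\Sym^d(G/K)$ for all $K\in\cK$. The condition on $z$ passes from a subspace to any larger one. Hence any finite family satisfying it generates a datum.

The next lemma supplies the substitutions mentioned in the introduction. The first half of its proof is a version of Christ's theorem on finite witnesses \cite{C1}. We use the same letter for a linear map and for its symmetric powers.

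\begin{lemma}\label{cycle}
For every datum $(G,\cK,z)$ there are a finite-dimensional rational vector space $G'$, an element $z'\in\Sym^dG'$, linear surjections $\alpha_1,\dots,\alpha_s:G'\to G$ and signs $\epsilon_1,\dots,\epsilon_s$ such that

{\rm(i)} for each $K\in\cK$, the indices can be divided into pairs $\{l,l'\}$ with $\epsilon_l=-\epsilon_{l'}$ and $\alpha_l\equiv\alpha_{l'}\pmod K$;

{\rm(ii)} each $\alpha_lz'$ is a rational multiple of $z$, and $\sum_l\epsilon_l\alpha_lz'=z$.
\end{lemma}

\begin{proof}
Write $G=\Q^k$ and let $R$ be the group ring $\Q[\Z^k]$. The map $[v]\mapsto e^v$ identifies the completion of $R$ at its augmentation ideal with $\widehat R=\prod_{i\ge0}\Sym^iG$. Let $J_K$ be the ideal of $R$ generated by the elements $[v]-1$ with $v\in K\cap\Z^k$. Since $e^v-1$ is $v$ times a unit, we have $J_K\widehat R=K\widehat R$, and this ideal contains $z$.

The completion is flat, so extension of ideals commutes with finite intersections \cite[Theorems 7.4 and 8.8]{M}. Thus $z\in(\bigcap_KJ_K)\widehat R$. As $R$ is dense in $\widehat R$, some element $\sum c_v[v]$ of $\bigcap_KJ_K$ agrees with $z$ up to degree $d$. Then $\sum c_vv^d=d!\,z$, and the $c_v$ sum to zero over each coset of each $K$. Clear denominators and separate the positive and negative coefficients. We obtain two lists $v_1,\dots,v_n$ and $w_1,\dots,w_n$ in $G$ which are rearrangements of each other modulo every $K\in\cK$, and which satisfy
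$$\sum_iv_i^d-\sum_iw_i^d=bz$$
for a positive integer $b$.

Let $G'=\Q^n\oplus G$, let $e_1,\dots,e_n$ be the standard basis of $\Q^n$, and put
$$z'=\frac1{b\,n!}\Big(\sum_ie_i^d-\sum_iw_i^d\Big).$$
For each permutation $\rho$ of $\{1,\dots,n\}$ take the two maps
$$\alpha^+_\rho(t,g)=g+\sum_it_iv_{\rho(i)},\qquad \alpha^-_\rho(t,g)=g+\sum_it_iw_{\rho(i)},$$
with the indicated signs. If $w_i\equiv v_{\theta(i)}\pmod K$ for a permutation $\theta$, then $\alpha^-_\rho\equiv\alpha^+_{\theta\rho}\pmod K$. This proves (i). Also $\alpha_\rho^+z'=z/n!$ and $\alpha_\rho^-z'=0$, which proves (ii).
\end{proof}

\section{Certain Abelian Extensions}

We begin by recalling the box seminorms. Let $\bH=(H_1,\dots,H_n)$ be a list of subspaces, and let $\bH_i$ be the list with $H_i$ deleted. Put $\mu_\emptyset=\mu$. The measure $\mu_\bH$ on $X^{\{0,1\}^n}$ is the relatively independent square of $\mu_{\bH_n}$ over the sets invariant under the diagonal action of $H_n$. For bounded $f$ and $n\ge1$ set
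$$\|f\|_\bH^{2^n}=\int\prod_\omega C^{|\omega|}f(x_\omega)\,d\mu_\bH,$$
where $C$ is complex conjugation. The following facts are standard; see Host \cite{H}, and Tao and Ziegler \cite{TZ} for subgroups of a countable abelian group.

\begin{itemize}
\item[(Z1)] Reordering $\bH$ only permutes the coordinates of $\mu_\bH$. The quantity $\|\cdot\|_\bH$ is a seminorm, and $|\int\prod f_\omega(x_\omega)\,d\mu_\bH|\le\prod\|f_\omega\|_\bH$. For $n\ge2$, $\|f\|_\bH^{2^n}$ is the limit of the F\o lner averages of $\|\Delta_hf\|_{\bH_i}^{2^{n-1}}$ over $h\in H_i$.

\item[(Z2)] There is a factor $\cZ_\bH=\cZ_\bH(X)$ such that $\|f\|_\bH=0$ if and only if $\E(f|\cZ_\bH)=0$. It is generated by the dual functions $\E_{\mu_\bH}(\prod_{\omega\ne0}f_\omega(x_\omega)\,|\,x_0)$. These are the iterated weak limits of the averages of $\prod_{\omega\ne0}T^{\omega\cdot h}f_\omega$ over $h\in\prod H_i$. The factor increases when the list is lengthened, and $\cZ_{(H)}=\cI(H)$.
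\end{itemize}

We say that $X$ has \emph{type} $\bH$ if $\cZ_\bH$ is the whole $\sigma$-algebra. By (Z2), the factor $\cZ_\bH$ of a quotient system $\cY$ is $\cY\cap\cZ_\bH(X)$. So factors and joinings of systems of type $\bH$ have type $\bH$. The measure $\mu_\bH$ and the dual functions can be computed on the ergodic components of $\sum H_i$, and hence so can $\cZ_\bH$. A phase polynomial of degree at most $d$ is a dual function for the list of $d+1$ copies of $G$.

We also need two facts about an ergodic action of a countable group on $X$ with a factor $Y$; see \cite{F}, \cite{Zi} and \cite{Gl}. For a compact metrizable group $L$, a closed subgroup $L_0$ and an $L$-valued cocycle $\rho$ on $Y$, the skew product $Y\times_\rho L/L_0$ is called an isometric extension of $Y$.

\begin{itemize}
\item[(I1)] There is an intermediate isometric extension $X_0$ of $Y$ such that every invariant function on $X\times_YX$ is measurable for $X_0\times_YX_0$. One can write $X_0=Y\times_\rho L/L_0$ so that $L$ acts faithfully on $L/L_0$ and $Y\times_\rho L$ is ergodic.

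\item[(I2)] Every factor of an ergodic system $Y\times_\rho L$ which contains $Y$ consists of the sets invariant under right translation by some closed subgroup of $L$.
\end{itemize}

For $n\ge2$ put $\cZ^-(X)=\bigvee_i\cZ_{\bH_i}(X)$. The following theorem says that, after an extension, a system of type $\bH$ is abelian over $\cZ^-$. Its third step is the commutator argument of \cite[\S6]{HK}.

\begin{theorem}\label{abelian}
Let $X$ have type $\bH=(H_1,\dots,H_n)$ with $n\ge2$, and let $H=\sum H_i$. Then $\widetilde X=X^\N_{\cZ^-(X)}$ is generated by $H$-eigenfunctions over $\cZ^-(\widetilde X)$.
\end{theorem}

\begin{proof}
Only the action of $H$ is involved. We first prove the assertion on almost every $H$-ergodic component of $\widetilde X$. Since $\cI(H)\subset\cZ^-(X)$, we may assume for this purpose that $X$ is $H$-ergodic. Let $Y$ be the factor $\cZ^-(X)$.

{\bf Step 1. $X$ is an isometric extension of $Y$.}
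Let $P_i$ be the projection of $L^2(X\times_YX)$ onto the $H_i$-invariant functions. Let $f$ be nonzero with $|f|\le1$, so that $\|f\|_\bH>0$. By (Z2),
$$\|\Delta_hf\|_{\bH_i}^{2^{n-1}}=\|\E(\Delta_hf|Y)\|_{\bH_i}^{2^{n-1}}\le\|\E(\Delta_hf|Y)\|_2 .$$
By the mean ergodic theorem, the average of $\|\E(\Delta_hf|Y)\|_2^2$ over $H_i$ is $\|P_i(f\otimes\overline f)\|_2^2$. Hence (Z1) gives $P_i(f\otimes\overline f)\ne0$.

Call a bounded function $\kappa$ on $X\times_YX$ positive if it is the kernel of a positive operator on almost every fibre over $Y$. Each $P_i$ preserves positivity, being a limit of averages of translations. If $\kappa$ is positive and nonzero, choose a bounded $u$ such that the fibrewise image $f=\kappa u$ is nonzero. By the Cauchy--Schwarz inequality, $c\kappa-f\otimes\overline f$ is positive for some constant $c$. Therefore $P_i\kappa\ne0$.

It follows that $P_1\cdots P_n(f\otimes\overline f)\ne0$ for every bounded $f\ne0$. The operator $P_1\cdots P_n$ is the projection onto the $H$-invariant functions. By (I1), no bounded nonzero $f$ is orthogonal to $L^2(X_0)$. So $X=Y\times_\rho L/L_0$, with $L$ and $\rho$ as in (I1).

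{\bf Step 2. The components of $\widetilde X$.}
We have $\widetilde X=Y\times_\rho(L/L_0)^\N$. Almost every sequence $\xi\in(L/L_0)^\N$ is dense in $L/L_0$, and so has trivial stabilizer in $L$. The images of the ergodic measure on $Y\times_\rho L$ under the maps $(y,l)\mapsto(y,l\xi)$ average to the measure of $\widetilde X$. Thus almost every component $X'$ of $\widetilde X$ is isomorphic to $Y\times_\rho L$.

The system $X'$ has type $\bH$. Moreover $\cZ^-(X')$ contains $Y$, because $Y$ is generated by systems of the types $\bH_i$. By (I2), $\cZ^-(X')$ is the algebra of sets invariant under a closed subgroup $L_1\subset L$. This subgroup acts freely on $X'$ and commutes with $H$.

{\bf Step 3. $L_1$ is abelian.}
We work on $X'$. For $a\in L_1$ and bounded $f$, the function $f-f\circ a$ has zero conditional expectation on $\cZ^-$. So $\|f-f\circ a\|_{\bH_i}=0$ for every $i$. By (Z1), applying $a$ to the single coordinate $x_0$ preserves $\mu_{\bH_i}$. This transformation commutes with the diagonal action of $H_i$. Consequently $\mu_\bH$ is preserved when $a$ is applied at both ends of the edge of $\{0,1\}^n$ which leaves $0$ in direction $i$.

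Apply $a\in L_1$ on the edge in direction $1$ and $b\in L_1$ on the edge in direction $2$. The two edges meet only at $0$. The commutator of the two transformations therefore applies $[a,b]$ to $x_0$ alone, and it preserves $\mu_\bH$. Hence $\|f-f\circ[a,b]\|_\bH=0$ for all bounded $f$. As $X'$ has type $\bH$, we get $[a,b]=1$.

Using a Borel section of $L\to L/L_1$, we can write $X'$ as a skew product over $\cZ^-(X')$ with fibre $L_1$. The characters of $L_1$ are $H$-eigenfunctions over $\cZ^-(X')$, and so are the unimodular functions on the base. Thus the eigenfunctions span a dense subspace of $L^2(X')$.

{\bf Step 4. Assembling the components.}
We return to general $X$. Let $\mu_a$ be the $H$-ergodic components of $\widetilde X$, and let $f\in L^2(\widetilde X)$ be nonzero. For almost every $a$ with $f\ne0$ in $L^2(\mu_a)$ there is $F_a\in L^2(\mu_a)$ such that
$$|F_a|=1,\qquad \Delta_hF_a=\E_{\mu_a}(\Delta_hF_a|\cZ^-)\quad(h\in H),\qquad {\rm Re}\int f\overline{F_a}\,d\mu_a>0 .$$
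Fix a countable set of bounded Borel functions which is dense in every $L^2(\mu_a)$. Code $F_a$ by a sequence from this set whose $k$-th increment has norm at most $2^{-k}$. The displayed conditions are Borel in $a$ and the code. The Jankov--von Neumann theorem \cite[Theorem 18.1]{K} lets us choose the code measurably in $a$. Put $F_a=1$ on the remaining components.

The $F_a$ now form a measurable function $F$ on $\widetilde X$. Since $\cI(H)\subset\cZ^-$, conditional expectations on $\cZ^-$ can be computed componentwise. So $F$ is an $H$-eigenfunction over $\cZ^-(\widetilde X)$ which is not orthogonal to $f$. As $f$ was arbitrary, the theorem follows.
\end{proof}

\section{Monomials and Intersections of Factors}

Let $(G,\cK,z)$ be a datum and $X$ a system.

\begin{defn}
For $H\in\cK$, an \emph{$H$-monomial} is a product $\prod_{K\in\cK,\,K\subset H}F_K$ in which each $F_K$ is unimodular and $K$-invariant.
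\end{defn}

The $H$-monomials form a $G$-invariant group, which increases with $H$. They can also be \emph{glued}: a function which agrees with an $H$-monomial on each piece of a countable partition into $H$-invariant sets is an $H$-monomial. Indeed, the pieces are $K$-invariant for $K\subset H$, so the factors $F_K$ can be glued separately.

Fix $H\in\cK$ and a factor $\cY\supset\cI(H)$. Let $M$ be a countable $G$-invariant group of $H$-monomials which are $H$-eigenfunctions over $\cY$. For a factor $\cC\supset\cY$, let $M(\cC)$ be the factor generated by $\cY$ and the functions $\E(F|\cC)$, $F\in M$. By Lemma \ref{zeroone}, it is contained both in $\cC$ and in the factor generated by $\cY$ and $M$.

The next theorem shows that the monomials which survive in such an intersection can be rearranged into eigenfunctions of a larger group.

\begin{theorem}\label{intersection}
Let $H'\in\cK$ and let $\cY\subset\cC\subset\cC'$ be factors. Suppose that $\cC'$ is generated by $H'$-eigenfunctions over $\cC$. In $\widetilde X=X^\N_\cC$, let $\cD$ be the join of $M(\cC)$ and the algebra of all $H$-invariant sets of $\widetilde X$. Then $M(\cC')$ is contained in the factor generated by $\cD$ and by the $H$-monomials of $\widetilde X$ which are $(H+H')$-eigenfunctions over $\cD$.
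\end{theorem}

\begin{proof}
For $F\in M$ write $\E(F|\cC)=1_{E(F)}F$ as in Lemma \ref{zeroone}. Define a label on $\widetilde X$ by
$$\ell_F=\big(F(x_0)\overline{F(x_k)}\big)_{k\ge1}\in\T^\N .$$
It is $H$-invariant, because $\Delta_hF$ is $\cC$-measurable for $h\in H$. It is multiplicative in $F$, and $T^g\ell_F=\ell_{T^gF}$ for $g\in G$. By the law of large numbers, the averages of its entries converge to $1_{E(F)}$. Hence, almost everywhere,
\begin{equation}\label{labels}
\ell_F=\ell_{F'}\quad\Longleftrightarrow\quad x_0\in E(F\overline{F'}).
\end{equation}
On the set (\ref{labels}), the function $F\overline{F'}$ agrees with $\E(F\overline{F'}|\cC)$, which is $\cD$-measurable.

Let $U$ be an $H'$-eigenfunction over $\cC$. Define $H$-invariant weights on $X$ by
$$w_F=\E\Big(\big|\E(F\overline U|\cC)\big|^2\,\Big|\,\cI(H)\Big),\qquad F\in M.$$
They have three properties. First, $T^gw_F=w_{T^gF}$ for $g\in H'$, since $\Delta_gU$ is unimodular and $\cC$-measurable. Second, $w_F=w_{F'}$ on the set (\ref{labels}). Third, consider the set where $F_1,\dots,F_s$ have distinct labels. By (\ref{labels}) it comes from an $H$-invariant subset of $X$, on which the $F_i$ are conditionally orthonormal over $\cC$. Bessel's inequality gives $\sum_iw_{F_i}\le1$ there.

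Consequently, at almost every point of $\widetilde X$, the set of pairs
$$\{(w_F,\ell_F):F\in M,\ w_F>0\}$$
can be listed in order of decreasing weight. Each tie involves finitely many labels, and we break it by a fixed Borel linear order on $\T^\N$. Let $n_F$ be the position of $(w_F,\ell_F)$ in this list, with $n_F=0$ if $w_F=0$. The functions $n_F$ are measurable and $H$-invariant. Since $T^g$ permutes $M$, the list itself is $H'$-invariant, and
\begin{equation}\label{equivariant}
T^gn_F=n_{T^gF}\qquad(g\in H').
\end{equation}

Enumerate $M$. For $k\ge1$, let $\Gamma_k$ be equal at each point to the value of the first $F$ with $n_F=k$. Put $\Gamma_k=1$ on the set where there is no such $F$; this set is $(H+H')$-invariant. By gluing, $\Gamma_k$ is an $H$-monomial and an $H$-eigenfunction over $\cD$.

Let $g\in H'$. By (\ref{equivariant}), there is a countable partition into $H$-invariant sets on each of which $\Delta_g\Gamma_k$ is either $1$ or of the form $F\overline{F'}$ with $n_F=n_{F'}=k$. In the second case the labels of $F$ and $F'$ agree. So $\Delta_g\Gamma_k$ is $\cD$-measurable, and $\Gamma_k$ is an $(H+H')$-eigenfunction over $\cD$.

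For the same reason, $1_{\{n_F=k\}}F\overline{\Gamma_k}$ is $\cD$-measurable for every $F\in M$. Summing over $k$, we see that $1_{\{w_F>0\}}F$ is measurable for the factor in the statement.

Finally, let $U$ run through a countable group of $H'$-eigenfunctions over $\cC$ which generates $\cC'$. Let $E_0\in\cI(H)$ be the set where all the corresponding weights $w_F$ vanish. Then $1_{E_0}F$ is orthogonal to every space $U\cdot L^\infty(\cC)$, so $\E(F|\cC')=0$ on $E_0$. By Lemma \ref{zeroone}, $\E(F|\cC')=1_{E'}F$ for an $H$-invariant set $E'$ disjoint from $E_0$. This function is therefore measurable for the factor in the statement.
\end{proof}

\section{Towers of Factors}

In this section we prove Theorem \ref{ergodic}. The degree $d$ stays fixed, while the datum and the system will change.

Given a datum $(G,\cK,z)$ and a system $X$, let $\cP$ be the factor generated by the phase polynomials of degree at most $d-1$. It contains $\cI(G)$. Every phase polynomial of degree at most $d$ is a $G$-eigenfunction over $\cP$. For $r\ge0$ put
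$$\cB_r=\cP\vee\bigvee_{K\in\cK,\ \codim K\le r}\cI(K).$$
For a factor $\cY$, let $\sM_q\cY$ be generated by $\cY$ and by all $H$-monomials which are $H$-eigenfunctions over $\cY$, where $H\in\cK$ and $\codim H\le q$. For a word $w=q_1\dots q_n$ with letters in $\{0,\dots,r\}$, define
$$\cB_{r,w}=\sM_{q_n}\cdots\sM_{q_1}\cB_r .$$

These factors can only increase when $X$ is extended or $\cK$ is enlarged. They are also unchanged if another space acts through a linear surjection $\alpha:G'\to G$ and each $K$ is replaced by $\alpha^{-1}K$.

Let $A(r,w)$ denote the following assertion.

\begin{quote}
For every datum $(G,\cK,z)$ and every system, each $\cB_{r,w}$-measurable phase polynomial $\Phi$ of degree at most $d$ satisfies $\sigma_\Phi(z)=1$ almost everywhere.
\end{quote}

We write $wq$ for the word $w$ followed by the letter $q$, and $q^n$ for the letter $q$ repeated $n$ times.

\begin{lemma}\label{stepA}
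$A(r,w)$ implies $A(r,w0)$.
\end{lemma}

\begin{proof}
Let $\cY=\cB_{r,w}$ and suppose that $\Phi$ is $\sM_0\cY$-measurable. Consider the $G$-monomials $F$ which are $G$-eigenfunctions over $\cY$. The spaces $F\cdot L^\infty(\cY)$ span a dense subspace of $L^2(\sM_0\cY)$. So on any invariant set of positive measure, some $\E(\Phi\overline F|\cY)$ does not vanish identically. By Lemma \ref{zeroone}, it equals $\Phi\overline F$ on an invariant subset of positive measure. By exhaustion and gluing we obtain
\begin{equation}\label{factorization}
\Phi=\Psi\prod_{K\in\cK}F_K,
\end{equation}
where all the functions are unimodular, $\Psi$ is $\cY$-measurable and $F_K$ is $K$-invariant.

Take $G'$, $z'$, $\alpha_l$ and $\epsilon_l$ from Lemma \ref{cycle}. Let $g'\in G'$ act on $X^s$ by $T^{\alpha_lg'}$ in the $l$-th coordinate. Consider the probability measures on $X^s$ with all marginals equal to $\mu$ and with the following property: whenever $K\in\cK$ and $\alpha_l\equiv\alpha_{l'}\pmod K$,
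\begin{equation}\label{matching}
f(x_l)=f(x_{l'})\quad\text{a.e., for all }f\in L^\infty(\cI(K)).
\end{equation}
The diagonal measure is one of them. They form a $G'$-invariant convex set, which is compact for the topology of convergence on products of bounded functions. By the Markov--Kakutani theorem, one of them is $G'$-invariant. Let $X'$ be the resulting system.

Let $\cK'$ be generated under sums by the subspaces $\alpha_l^{-1}K$. By Lemma \ref{cycle}(ii), $(G',\cK',z')$ is a datum. The function
$$\Phi'=\prod_l\Phi(x_l)^{\epsilon_l}$$
is a phase polynomial of degree at most $d$ on $X'$. Insert (\ref{factorization}). By Lemma \ref{cycle}(i) and (\ref{matching}), all the factors $F_K$ cancel, and $\Phi'=\prod_l\Psi(x_l)^{\epsilon_l}$. Hence $\Phi'$ is measurable for the factor $\cB_{r,w}$ of the new system and datum.

Now $A(r,w)$ gives $\sigma_{\Phi'}(z')=1$. By (\ref{matching}) with $K=G$, invariant functions agree in all coordinates. Thus
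$$1=\sigma_{\Phi'}(z')=\sigma_\Phi\Big(\sum_l\epsilon_l\alpha_lz'\Big)(x_1)=\sigma_\Phi(z)(x_1),$$
as required.
\end{proof}

\begin{lemma}\label{stepB}
Let $1\le q\le r$. If $A(r,w(q-1)^n)$ holds for all $n$, then so does $A(r,wq)$.
\end{lemma}

\begin{proof}
Let $\cY=\cB_{r,w}$ and suppose that $\Phi$ is $\sM_q\cY$-measurable. Let $H_1,\dots,H_n$ be the members of $\cK$ of codimension at most $q$. Since $q\le r$, we have $\cI(H_i)\subset\cY$. We can write $\sM_q\cY=\bigvee_i\cA_i$, where $\cA_i$ is generated by $\cY$ and a countable $G$-invariant group $M_i$ of $H_i$-monomials which are $H_i$-eigenfunctions over $\cY$. If $\codim H_i<q$, then $\cA_i\subset\sM_{q-1}\cY$.

Suppose that $\codim H_i=q$. Let $\cC_i$ be the factor generated by $\cY$, by $\Phi$ and by the $\cA_k$ with $k\ne i$. Apply Lemma \ref{replace} to these indices in turn. Since $M_i(\cC_i)\subset\cA_i$, each application leaves the hypotheses of the next one valid. We find that $\Phi$ remains measurable for the join when every such $\cA_i$ is replaced by $M_i(\cC_i)$.

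Adjoining $\Phi$ and the $\cA_k$ one at a time gives a chain of factors
$$\cY=\cC_i^0\subset\cC_i^1\subset\dots\subset\cC_i^n=\cC_i .$$
Each is generated by $H'$-eigenfunctions over the preceding one, where $H'$ is $G$ or some $H_k$ with $k\ne i$. In either case $H'\not\subset H_i$. So $H_i+H'$ belongs to $\cK$ and has codimension at most $q-1$.

Apply Theorem \ref{intersection} to every step of every chain, and pass to a common extension $\widetilde X$. Its factor $\widetilde\cY=\cB_{r,w}(\widetilde X)$ contains $\cY$ and all the $H_i$-invariant sets of $\widetilde X$. Starting from $M_i(\cY)=\cY$, induction on $t$ gives
$$M_i(\cC_i^t)\subset\sM_{q-1}^t\widetilde\cY .$$
Hence $\Phi$ is measurable for $\cB_{r,w(q-1)^n}(\widetilde X)$, and $\sigma_\Phi(z)=1$.
\end{proof}

\begin{lemma}\label{stepC}
Let $r\ge1$. If $A(r-1,(r-1)^n)$ holds for all $n$, then so does $A(r,\emptyset)$.
\end{lemma}

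\begin{proof}
We first make a claim. Let $K\in\cK$ act trivially on a system $X_1$ of type $\bH=(H_1,\dots,H_n)$, where each $H_i\in\cK$ contains $K$ and has codimension at most $r-1$. Then $X_1$ is contained in the factor $\sM_{r-1}^{n-1}\cB_{r-1}$ of some extension.

For $n=1$ this holds because $H_1$ acts trivially. For $n\ge2$, take the extension $\widetilde X_1$ of Theorem \ref{abelian}, and let $H=\sum H_i\in\cK$. The group $K$ acts trivially on $\widetilde X_1$, so every unimodular function there is an $H$-monomial. Thus $\widetilde X_1=\sM_{r-1}\cZ^-(\widetilde X_1)$. Apply the induction hypothesis to each of the systems $\cZ_{\bH_i}(\widetilde X_1)$ and pass to a common extension. This proves the claim.

Now let $\Phi$ be $\cB_r$-measurable, and let $K\in\cK$ have codimension $r$. Form the list $\bH^K$ of all other members of $\cK$ of codimension at most $r$, followed by $d+1$ copies of $G$. By (Z2), the factor $\cZ_{\bH^K}$ contains $\cP$ and the algebras $\cI(K')$ of these other members, and it makes $\Phi$ measurable. Conditional expectation on it commutes with the action, and so preserves $K$-invariance. Applying Lemma \ref{replace} to each such $K$ in turn, we may replace $\cI(K)$ in the definition of $\cB_r$ by
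$$\cA_K=\cI(K)\cap\cZ_{\bH^K},$$
and $\Phi$ remains measurable.

The system $\cA_K$ has type $\bH^K$, and $K$ acts trivially on it. Its box measure does not change if $K$ is added to each subspace in the list. The resulting subspaces strictly contain $K$, so their codimension is at most $r-1$. The claim therefore applies to every $\cA_K$. In a common extension, $\Phi$ is measurable for $\cB_{r-1,(r-1)^n}$ for some $n$. Hence $\sigma_\Phi(z)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
We first check $A(0,\emptyset)$. Here $\cB_0=\cP$. Let $E=\{\sigma_\Phi(z)\ne1\}$, an invariant set. If $\Psi$ is a phase polynomial of degree at most $d-1$, then $\Phi\overline\Psi$ has the same symbol as $\Phi$. Lemma \ref{meanzero}, applied on ergodic components, gives $\int_E\Phi\overline\Psi=0$. Such $\Psi$ span a dense subspace of $L^2(\cP)$. So if $\Phi$ is $\cP$-measurable, then $E$ is a null set.

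Next, for fixed $r$, the assertion $A(r,w)$ implies $A(r,wq)$ for all words $w$ and all $q\le r$. For $q=0$ this is Lemma \ref{stepA}. If it is known for $q-1$, then $A(r,w)$ gives $A(r,w(q-1)^n)$ for every $n$, and Lemma \ref{stepB} applies. Together with Lemma \ref{stepC}, this proves $A(r,\emptyset)$ for all $r$ by induction.

Finally, let $\cK$ be generated by $K_1,\dots,K_N$ and $G$, and take $r=\dim G$. By Lemma \ref{zeroone}, $\E(\Phi|\cB_r)=1_{E'}\Phi$ for an invariant set $E'$. The function $1_{E'}\Phi+1_{X\setminus E'}$ is a $\cB_r$-measurable phase polynomial of degree at most $d$. Hence $\sigma_\Phi(z)=1$ on $E'$. Since $\cI(G)\subset\bigvee_j\cI(K_j)\subset\cB_r$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $G\subset\R^m$ be a finite-dimensional $\Q$-subspace and put $K_j=G\cap\ker\pi_j$. An element $z\in\Sym^dG$ defines a differential operator $z(\partial)$ through $v_1\cdots v_d\mapsto\partial_{v_1}\cdots\partial_{v_d}$. We call $z(\partial)$ a \emph{rational annihilator} if $d\ge1$ and $z$ has zero image in every $\Sym^d(G/K_j)$. The first lemma holds for arbitrary real maps $\pi_j$.

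\begin{lemma}\label{transfer}
Let $z(\partial)$ be a rational annihilator of order $d$. Suppose that $S_\nu\to S$ in $C^d_{\rm loc}(\R^m)$, that $\lambda_\nu\to+\infty$, and that $z(\partial)S\ne0$ almost everywhere on $\{\varphi\ne0\}$. Then $\|\Lambda(\lambda_\nu S_\nu)\|\to0$.
\end{lemma}

\begin{proof}
Suppose not. After passing to a subsequence, there are Borel functions $|f_{j,\nu}|\le1$ for which the integrals (\ref{form}) converge to a nonzero limit. Let $\gamma$ be the standard Gaussian density, $\psi=\varphi/\gamma$ and $\varepsilon_\nu=\lambda_\nu^{-1/d}$. Let
$$X=\R^m\times\T^G\times(\mathbb D^G)^N,$$
where $\mathbb D$ is the closed unit disc. The group $G$ acts trivially on $\R^m$ and by shifts on the other factors. Let $\mu_\nu$ be the image of $\gamma\,dx$ under
$$\Xi_\nu(x)=\Big(x,\ \big(e^{i\lambda_\nu S_\nu(x+\varepsilon_\nu v)}\big)_{v\in G},\ \big(f_{j,\nu}(\pi_j(x+\varepsilon_\nu v))\big)_{j\le N,\,v\in G}\Big).$$
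These measures are tight, so we may assume that they converge weakly to a probability measure $\mu$.

The points $T^g\Xi_\nu(x)$ and $\Xi_\nu(x+\varepsilon_\nu g)$ differ only in the first coordinate, by $\varepsilon_\nu g$. Also $\|\gamma(\cdot+\varepsilon_\nu g)-\gamma\|_1\to0$. Hence $\mu$ is invariant.

Let $\Phi$ and $F_1,\dots,F_N$ be the coordinates on $X$ with index $v=0$. Each $F_j$ is $K_j$-invariant. Since $\lambda_\nu\varepsilon_\nu^d=1$, the $d$-fold additive difference of $\lambda_\nu S_\nu$ with steps $\varepsilon_\nu v_1,\dots,\varepsilon_\nu v_d$ converges locally uniformly to $\partial_{v_1}\cdots\partial_{v_d}S$. Thus, $\mu$-almost everywhere,
$$\Delta_{v_1}\cdots\Delta_{v_d}\Phi=\exp\big(i\,\partial_{v_1}\cdots\partial_{v_d}S(x)\big).$$
So $\Phi$ is a phase polynomial of degree at most $d$, and $\sigma_\Phi(tz)=\exp(it\,z(\partial)S(x))$ for $t\in\Q$.

Apply Theorem \ref{ergodic} to all the elements $tz$. We find that $\E(\Phi|\bigvee_j\cI(K_j))$ vanishes almost everywhere on $\{z(\partial)S(x)\neq0\}$, and hence on $\{\psi(x)\ne0\}$. The function $\psi(x)$ is invariant, so
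$$\int\psi(x)\,\Phi\prod_jF_j\,d\mu=0 .$$
The same integral with respect to $\mu_\nu$ is $\Lambda(\lambda_\nu S_\nu;f_{1,\nu},\dots,f_{N,\nu})$. All the measures have first marginal $\gamma\,dx$, so we can pass to the limit by approximating $\psi$ in $L^1(\gamma\,dx)$ by bounded continuous functions. This is a contradiction.
\end{proof}

\begin{lemma}\label{algebraic}
Suppose that the $\pi_j$ have algebraic entries, and let $k\subset\R$ be a number field containing them. For every nondegenerate polynomial $P$ there is a rational annihilator, with $G=k^m$, such that $z(\partial)P(0)\ne0$.
\end{lemma}

\begin{proof}
Some homogeneous part of $P$, of degree $d\ge1$, is nondegenerate. By duality there is a symmetric tensor $\tau\in(\R^m)^{\otimes d}$ with $\pi_j^{\otimes d}\tau=0$ for all $j$ and $\tau(\partial)P(0)\ne0$. The equations $\pi_j^{\otimes d}\tau=0$ are defined over $k$, so we may take the entries of $\tau$ in $k$.

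The algebra $k\otimes_\Q\dots\otimes_\Q k$, with $d$ factors, is a finite product of fields. It therefore contains an idempotent $e$ such that the multiplication map sends the ideal generated by $e$ isomorphically onto $k$. For every $k$-vector space $V$, the quotient map $V^{\otimes_\Q d}\to V^{\otimes_kd}$ then restricts to an isomorphism on $eV^{\otimes_\Q d}$. Its inverse is a section which commutes with all $k$-linear maps.

Lift $\tau$ by this section, and let $z$ be the image of the lift in $\Sym^dG$. Then $z(\partial)=\tau(\partial)$, and $z$ has zero image in each $\Sym^d(k^{\kappa_j})$. Since $G/K_j$ embeds in $k^{\kappa_j}$, the operator $z(\partial)$ is a rational annihilator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Adding a degenerate polynomial to the phase does not change $\|\Lambda\|$. So if $P$ is degenerate, then $\|\Lambda(\lambda P)\|\ge|\int\varphi|$ for all $\lambda$.

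It remains to show that $\|\Lambda(P_\nu)\|\to0$ whenever $\deg P_\nu\le D$ and $\lambda_\nu=|P_\nu|_{\rm nd}\to\infty$. After subtracting a nearest degenerate polynomial, we have $P_\nu=\lambda_\nu S_\nu$, where $S_\nu$ has norm one and $|S_\nu|_{\rm nd}=1$. Every subsequence has a further subsequence along which $S_\nu$ converges to a nondegenerate polynomial $S$. Lemma \ref{algebraic} gives a rational annihilator for which $z(\partial)S$ is a nonzero polynomial. Its zero set has measure zero, and Lemma \ref{transfer} finishes the proof.
\end{proof}

\section{Applications}

We first prove Theorem \ref{second}.

\begin{proof}
We may assume $\lambda>0$, since the hypotheses are unchanged when $S$ is replaced by $-S$.

(i) By linear algebra there are finitely many points $v\in\R^m$ and numbers $c_v$ such that $\sum c_vS(v)\ne0$, while the $c_v$ sum to zero over each fibre of each $\pi_j$. The latter equations have integer coefficients, so we may take $c_v\in\Q$. Let $G$ be the rational span of the points, and put $z_d=\sum c_vv^d/d!$. Then $z_0=0$, and $z_d(\partial)$ is a rational annihilator for $d\ge1$. Taylor's formula gives
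$$\sum_dz_d(\partial)S(0)=\sum_vc_vS(v)\ne0 .$$
Hence some $z_d(\partial)S$ is a nonzero polynomial, and Lemma \ref{transfer} applies.

(ii) There are countably many rational annihilators with $G=k^m$. By Lemma \ref{algebraic}, applied to the Taylor polynomials of $S$, the corresponding sets $\{z(\partial)S\ne0\}$ cover almost all of $\{\varphi\ne0\}$. Split $\varphi$ into disjointly supported pieces accordingly. Lemma \ref{transfer} applies to each piece, and the tail of the sum is small in $L^1$.
\end{proof}

The next statement is an equidistribution property discussed in \cite{C1}. For rational maps, Christ proved there that the measure below is small when the arc is short.

\begin{theorem}
Let the maps $\pi_j$ and the phase $S$ be as in Theorem {\rm\ref{second}}, and let $B\subset\R^m$ have finite measure. As $|\lambda|\to\infty$,
$$\Big|\Big\{x\in B:\ \lambda S(x)-\sum_jg_j(\pi_jx)\in I\pmod{2\pi}\Big\}\Big|\longrightarrow\frac{|B|\,|I|}{2\pi},$$
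uniformly over all arcs $I\subset\R/2\pi\Z$ and all real measurable functions $g_j$.
\end{theorem}

\begin{proof}
Push Lebesgue measure on $B$ forward to $\R/2\pi\Z$ by the displayed function. For $n\ne0$, the $n$-th Fourier coefficient of the image has modulus at most $\|\Lambda(n\lambda S)\|$, with $\varphi=1_B$. This tends to zero for each $n$, and the Erd\H os--Tur\'an inequality gives the result.
\end{proof}

Theorem \ref{ergodic} also yields cancellation in complete exponential sums. Write $e_p(t)=e^{2\pi it/p}$.

\begin{theorem}
Suppose that the maps $\pi_j$ and the nondegenerate polynomial $P$ have integer coefficients. As $p\to\infty$ through the primes,
$$\sum_{x\in\mathbb F_p^m}e_p(aP(x))\prod_{j=1}^Nf_j(\pi_jx)=o(p^m),$$
uniformly over $a\in\mathbb F_p\setminus\{0\}$ and all functions $f_j$ on $\mathbb F_p^{\kappa_j}$ with $|f_j|\le1$.
\end{theorem}

\begin{proof}
For large $p$, the degenerate homogeneous parts of $P$ can be absorbed into the $f_j$. So we may assume that the part of highest degree $d$ is nondegenerate. Let $G=\Q^m$. By Lemma \ref{algebraic}, applied to that part, there is a rational annihilator of order $d$ with $z(\partial)P=c\in\Q\setminus\{0\}$.

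Suppose that the conclusion fails along a sequence of primes. Choose $(x,y)$ uniformly in $\mathbb F_p^m\times\mathbb F_p$, and consider the random variables
$$e_p(aP(x+yv)),\qquad f_j(\pi_j(x+yv)),\qquad v\in G .$$
Each is defined once $p$ is large, and we give it the value $1$ otherwise. Any weak limit of their joint laws is invariant under shifts. As in Lemma \ref{transfer}, we obtain a system with a phase polynomial $\Phi$ of degree at most $d$ and $K_j$-invariant functions $F_j$ such that $\int\Phi\prod_jF_j\ne0$.

The law of $\sigma_\Phi(z)$ is the limit of the laws of $e_p(acy^d)$. The map $y\mapsto acy^d$ is at most $d$-to-one, so this limit has no atoms. Thus $\sigma_\Phi(z)\ne1$ almost everywhere, which contradicts Theorem \ref{ergodic}.
\end{proof}

\end{document}
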